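\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Real{\mathbb R}\def\Co{\mathbb C}\def\V{\mathbb V}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\r{\mathfrak r}\def\n{\mathfrak n}
\def\f{\mathfrak f}\def\kk{\mathfrak k}\def\m{\mathfrak m}\def\s{\mathfrak s}
\def\lev{\mathfrak l}\def\un{\mathfrak u}\def\so{\mathfrak{so}}
\def\gl{\mathfrak{gl}}\def\spl{\mathfrak{sl}}\def\hol{\mathfrak{hol}}
\def\R{\mathcal R}\def\PP{\mathcal P}\def\A{\mathcal A}
\def\HH{\mathcal H}\def\OO{\mathcal O}\def\K{\mathcal K}\def\p{\partial}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\title{Holonomy algebras of pseudo-Riemannian and pseudo-K\"ahlerian manifolds of arbitrary index}
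\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify, in every signature, the holonomy algebras of pseudo-Riemannian manifolds whose Ricci tensor is non-degenerate at some point. Apart from one explicit family of exceptions, they are exactly the subalgebras of $\so(p,q)$ that contain the holonomy algebra of a semi-simple symmetric space. They are described by finite partially ordered sets, and we construct a metric for each of them. We then classify the holonomy algebras of pseudo-K\"ahlerian Einstein manifolds with non-zero scalar curvature, again in every signature. Finally, with no assumption on the curvature, we determine all possible reductive parts of holonomy algebras.
\end{abstract}

\section*{Introduction}

Parallel transport along the loops at a point of a pseudo-Riemannian manifold of signature $(p,q)$ defines a subgroup of $O(p,q)$, the \emph{holonomy group}. Its Lie algebra, the \emph{holonomy algebra}, determines the parallel tensor fields and distributions on the universal cover. The basic problem of the theory is to decide which subalgebras of $\so(p,q)$ arise in this way. Wu's theorem \cite{Wu} reduces it to \emph{weakly-irreducible} algebras, that is, to algebras without proper non-degenerate invariant subspaces.

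The irreducible holonomy algebras are known from the work of Berger \cite{Ber,Ber57} and its completions, see \cite{Br}. The difficulty lies in invariant isotropic subspaces. The Lorentzian case was settled by B\'erard Bergery and Ikemakhen \cite{BI}, Leistner \cite{Le} and Galaev \cite{Gmet}. Pseudo-K\"ahlerian manifolds of index 2 were treated in Galaev's thesis \cite{Gth}, which was revised in \cite{GLK}. In higher index, particular families have been studied, for instance in \cite{BInn,BT,Bou,FK}.

The closest result in arbitrary signature is due to Galaev \cite{GEin}. He proved that the holonomy algebra of an Einstein manifold with non-zero scalar curvature is the sum of a known reductive algebra and of certain modules over it. The proof uses only the existence of an algebraic curvature tensor of Einstein type. Metrics were constructed for index 2, and the construction in other signatures was left open. We shall see that not every algebra of this form is a holonomy algebra, and that not every holonomy algebra of this form belongs to an Einstein metric.

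In {\bf Section 1} we collect the facts that we need. In {\bf Section 2} we state the results, which hold in every signature.
\begin{itemize}
\item \emph{The holonomy algebras of manifolds whose Ricci tensor is non-degenerate at some point are exactly the algebras containing the holonomy algebra of a semi-simple symmetric space, with one family of exceptions.} These algebras are listed by means of partially ordered sets. The weakly-irreducible exceptions have neutral signature and are not holonomy algebras of any metric.
\item \emph{A subalgebra of $\un(p,q)$ from this list is the holonomy algebra of an Einstein metric with non-zero scalar curvature if and only if its partially ordered set avoids one explicit configuration.}
\item \emph{For arbitrary metrics, the reductive parts of the holonomy algebras are given by four explicit conditions.} This extends the theorems of Berger and Leistner to all signatures.
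\end{itemize}
The proofs occupy {\bf Sections 3--6}, and {\bf Section 7} contains examples.

The algebraic Theorem \ref{Talg} is essentially Galaev's theorem from \cite{GEin}, with a weaker hypothesis and in a combinatorial form. The new content is in Theorems \ref{Thol}--\ref{Tred}. One special metric in Section 4 comes from \cite{DM,CM}. The use of K\"ahler potentials to prescribe holonomy follows \cite{GLK}, and the metrics of Section 6 extend those of \cite{Gmet,Gnote}.

All our metrics are local. Two questions are not answered here. If the Ricci tensor is degenerate everywhere, we determine the reductive part but not the nilpotent ideal. Outside the pseudo-K\"ahlerian case, we do not decide which algebras of our list belong to Einstein metrics.

\section{Definitions and facts}

Let $V=\Real^{p,q}$ with the metric $\eta$, and let $\V=V\otimes\Co$. We identify vectors with covectors and $\so(V)$ with $\Lambda^2V$. Manifolds are smooth and connected, and we pass to the universal cover when convenient. A subspace of $\V$ invariant under the holonomy algebra then defines a parallel complex subbundle, denoted by the same letter.

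For $\g\subset\so(V)$, let $\R(\g)$ be the space of $\g$-valued 2-forms on $V$ satisfying the first Bianchi identity. One has $\R(\g)\subset S^2\g$. Let $\PP(\g)$ be the space of linear maps $P:V\to\g$ for which the cyclic sum of $\eta(P(X)Y,U)$ vanishes. We call $\g$ a \emph{Berger algebra} if it is spanned by the values of the elements of $\R(\g)$. Holonomy algebras are Berger algebras by the Ambrose--Singer theorem. If $\g$ preserves an orthogonal decomposition $V=V'\oplus V''$, then the Bianchi identity gives
\begin{equation}\label{split}
\R(\g)=\R(\g\cap\so(V'))\oplus\R(\g\cap\so(V'')).
\end{equation}
The same holds for $\PP$, and over $\Co$.

\begin{theorem}[\cite{Ber,Le}]\label{BL}
An irreducible subalgebra $\kk\subset\so(n)$ spanned by the values of $\R(\kk)$, or by those of $\PP(\kk)$, is a Riemannian holonomy algebra. Either it is the isotropy algebra of a symmetric space of compact type, or it is one of $\mathfrak{su}(m)$, $\mathfrak{sp}(m)$, $\g_2$, $\mathfrak{spin}(7)$. In the second case all elements of $\R(\kk)$ are Ricci-flat.
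\end{theorem}

\begin{lem}\label{Lcr}
Let $\h\subset\so(V)$ be completely reducible and spanned by the values of $\R(\h)$ or of $\PP(\h)$. Then $\h_\Co$ is the complexification of a Riemannian holonomy algebra. In particular, $\h$ is a Berger algebra.
\end{lem}
\begin{proof}
Decompose $\V$ orthogonally into weakly-irreducible submodules $\V_i$. By \eqref{split}, $\h_\Co$ is the direct sum of ideals $\h_i\subset\so(\V_i)$. Each $\V_i$ is irreducible or has the form $U\oplus U^*$ with $U$ irreducible. So the centre of $\h_i$ is zero or consists of the scalars on $U$, and $\h_i$ has a real form generating a compact group. This group preserves a Euclidean real form of $\V_i$ and acts on it irreducibly. Since $\R$ and $\PP$ commute with complexification, Theorem \ref{BL} applies.
\end{proof}

Let $Z\in\so(V)$ be diagonalizable over $\Real$. We call its eigenvalues on tensors \emph{weights}. Let $\lev_Z$ and $\un_Z$ be the parts of $\so(V)$ of weight zero and of positive weight.

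\smallskip
{\bf Definition.} \emph{If $\g\subset\lev_Z+\un_Z$ and the projection of $\g$ to $\lev_Z$ is completely reducible, then this projection is called a reductive part of $\g$.}
\smallskip

A reductive part always exists. Take a maximal invariant isotropic subspace $N$ and a composition series of it, and let $Z$ define the resulting flag. The module $N^\perp/N$ has no invariant isotropic subspaces, so it is completely reducible. A reductive part is the quotient of $\g$ by its largest ideal of nilpotent operators.

\begin{lem}\label{Lbar}
Let $\r$ be a reductive part of $\g$ and let $R\in\R(\g)$. The component $\bar R$ of weight zero belongs to $\R(\r)$, and $\Ric(R)$ is non-degenerate if and only if $\Ric(\bar R)$ is.
\end{lem}
\begin{proof}
The tensor $R\in S^2\g$ has only non-negative weights, and $\bar R\in S^2\r$. The Bianchi map and the Ricci contraction preserve weights. Hence $\bar R\in\R(\r)$, and the Ricci operator of $R$ is block triangular with the Ricci operator of $\bar R$ as its diagonal.
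\end{proof}

{\bf Definition.} \emph{A subalgebra $\r\subset\so(V)$ is an s-algebra if $\r_\Co$ is the complexified isotropy algebra of a Riemannian symmetric space of compact type.}
\smallskip

We use the following standard properties of s-algebras, see \cite{Ber57,Sim,KN,CS}.

\smallskip
{\bf (S1)} The module $\V$ is a sum $\bigoplus_{a\in I}V_a$ of pairwise non-isomorphic irreducible submodules. The set $I$ has two commuting involutions: $\eta$ pairs $V_a$ with $V_{a^*}$, and $\overline{V_a}=V_{\bar a}$. The algebra $\r_\Co$ is the direct sum of ideals $\r_a=\r_{a^*}$, where $\r_a$ acts only on $V_a+V_{a^*}$. If $a\ne a^*$, then $\r_a$ contains the operator equal to $1$ on $V_a$ and to $-1$ on $V_{a^*}$. By Schur's lemma and complete reducibility, $\r$ is therefore its own normalizer in $\so(V)$.

{\bf (S2)} There is a unique $\r$-invariant $R^0\in\R(\r_\Co)$ with $\Ric(R^0)=\eta$. By uniqueness it is real, and its values span $\r$. The bracket $[X,Y]=-R^0(X,Y)$ makes $\r+V$ a semi-simple Lie algebra and defines a symmetric space $(M_0,g_0)$ with holonomy algebra $\r$. Thus the s-algebras are the holonomy algebras of the semi-simple symmetric spaces, which are listed in \cite{Ber57}.

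{\bf (S3)} If $a\neq a^*$, then $\s_a=V_{a^*}+\r_a+V_a$ is a simple $|1|$-graded Lie algebra. The module $V_a$ is one of
\[E\otimes F,\qquad \Co^n,\qquad S^2\Co^n,\qquad\Lambda^2\Co^n,\qquad\Co^{16},\qquad\Co^{27},\]
and $\r_a$ is the sum of the scalars and of $\spl(E)\oplus\spl(F)$, $\so(n,\Co)$, $\spl(n,\Co)$, $\spl(n,\Co)$, $\so(10,\Co)$, $\mathfrak e_6$, respectively. The module $\Lambda^2V_a$ is zero or irreducible unless $V_a=E\otimes F$ with $\dim E,\dim F\ge2$. In that case it has the two components $S^2E\otimes\Lambda^2F$ and $\Lambda^2E\otimes S^2F$.

{\bf (S4)} An index $a\ne a^*$ is called \emph{flexible} if $\r_a=\gl(V_a)$, and \emph{rigid} otherwise. For rigid $a$, the first prolongation of $\r_a\subset\gl(V_{a^*})$ consists of the maps $[x,\cdot\,]$ with $x\in V_a$, the second prolongation is zero, and $\R(\r_a)$ is one-dimensional.

\section{Main results}

{\bf Definition.} \emph{An admissible triple $(\r,\prec,C)$ consists of
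\begin{itemize}
\item an s-algebra $\r\subset\so(V)$;
\item a strict partial order on $I$ such that $a\prec b\iff b^*\prec a^*\iff\bar a\prec\bar b$;
\item for each $a$ with $a\prec a^*$, a submodule $C_a\subset\Lambda^2V_a$, with $\overline{C_a}=C_{\bar a}$. If $a\prec b\prec a^*$ for some $b$, then $C_a=\Lambda^2V_a$. If there is no such $b$, then $C_a\neq0$.
\end{itemize}
The algebra of the triple is $\g=\r\ltimes\n$, where}
\begin{equation}\label{ndef}
\n_\Co=\sum_{a\prec b,\ b\ne a^*}V_a\wedge V_{b^*}\ +\sum_{a\prec a^*}C_a .
\end{equation}

Let $\A$ be the nilpotent associative algebra $\bigoplus_{a\prec b}\Hom(V_b,V_a)$. The definition gives
\begin{equation}\label{A2}
\A^2\cap\so(\V)\subset\n_\Co\subset\A ,
\end{equation}
so $\g$ is a Lie algebra. Let $Z$ act on $V_a$ by $\#\{b:a\prec b\}-\#\{b:b\prec a\}$. Then $Z$ is central in $\r$ and $\n\subset\un_Z$, so $\r$ is a reductive part of $\g$. The weakly-irreducible summands of $\g$ correspond to the minimal non-empty subsets of $I$ closed under comparability and under both involutions.

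\begin{theorem}\label{Talg}
For a subalgebra $\g\subset\so(p,q)$ the following conditions are equivalent:

{\rm(a)} some $R\in\R(\g)$ has non-degenerate Ricci tensor;

{\rm(b)} $\g$ contains an s-algebra;

{\rm(c)} $\g$ is the algebra of an admissible triple.
\end{theorem}

We call an index $a$ \emph{isolated} if $a\prec a^*$ and no other index is comparable with $a$. We call a triple and its algebra \emph{exceptional} if some isolated index $a$ satisfies
\[V_a=E\otimes F,\qquad C_a=S^2E\otimes\Lambda^2F,\qquad\dim E\ge2,\quad\dim F\ge3 .\]
The weakly-irreducible exceptional algebras have neutral signature, the smallest being $(6,6)$.

\begin{theorem}\label{Thol}
Let $\g$ be the algebra of an admissible triple.

{\bf 1)} If the triple is not exceptional, then $\g$ is the holonomy algebra of an analytic metric with non-degenerate Ricci tensor.

{\bf 2)} If the triple is exceptional, then $\g$ is not the holonomy algebra of any pseudo-Riemannian manifold.

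Consequently, the holonomy algebras of the manifolds whose Ricci tensor is non-degenerate at some point are exactly the algebras of the non-exceptional admissible triples.
\end{theorem}

Suppose that the algebra of a triple commutes with an orthogonal complex structure $J$. Then $J$ acts on each $V_a$ as $\pm i$. Let $I^+$ be the set of indices with the sign $+$. The set $I$ is the disjoint union of $I^+$ and $(I^+)^*$, and there are no relations between these two parts. So the triple is not exceptional. The map $a\mapsto a'=\bar a^*$ is an order-reversing involution of $I^+$. The Hermitian form on $\V^+=\bigoplus_{a\in I^+}V_a$ pairs $V_a$ with $V_{a'}$, and
\begin{equation}\label{gplus}
\g=\g^+\cap\un(\V^+),\qquad
\g^+=\bigoplus_{a\in I^+}\r_a\ \oplus\bigoplus_{a,b\in I^+,\ a\prec b}\Hom(V_b,V_a)\ \cong\ \g_\Co .
\end{equation}
Every finite partially ordered set with an order-reversing involution occurs as $I^+$. We write $a\lessdot c$ if $a\prec c$ and no index lies between them.

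\begin{theorem}\label{TKE}
A subalgebra $\g\subset\un(p,q)$ is the holonomy algebra of a pseudo-K\"ahlerian Einstein manifold with non-zero scalar curvature if and only if it has the form \eqref{gplus} and $I^+$ contains no pair $a\lessdot c$ such that $a$ is minimal, $c$ is maximal and both are rigid.
\end{theorem}

The last theorem concerns all metrics.

\begin{theorem}\label{Tred}
A completely reducible subalgebra $\r\subset\so(p,q)$ is a reductive part of a holonomy algebra if and only if one of the following conditions holds:

{\rm(a)} $\r$ is itself a holonomy algebra;

{\rm(b)} $\r$ preserves an isotropic line $L$ and induces a Berger algebra on $L^\perp/L$;

{\rm(c)} $\r$ preserves an isotropic subspace $N$ with $\dim N\ge2$ and a line in $N$;

{\rm(d)} $\r$ preserves an isotropic subspace $N$ with $\dim N\ge2$ and induces on $N^*$ an irreducible holonomy algebra of a torsion-free connection.
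\end{theorem}

By Lemma \ref{Lcr}, the algebra in (a) and the induced algebra in (b) are real forms of Riemannian holonomy algebras. The induced algebras in (d) are listed in \cite{Ber57,MS,Br}. In (c) and (d) there is no condition on the action on $N^\perp/N$.

\section{Proof of Theorem \ref{Talg}}

The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) follows from (S2). Assume (a).

\medskip
{\bf Step 1. The reductive part.} Let $\r\subset\lev_Z$ be a reductive part of $\g$, and let $\h$ be the ideal of $\r$ spanned by the values of $\R(\r)$. Then $\h$ is a completely reducible Berger algebra. By Lemma \ref{Lbar}, it has a curvature tensor with non-degenerate Ricci tensor. This excludes flat and Ricci-flat factors in Lemma \ref{Lcr}, so $\h$ is an s-algebra. Both $\r$ and $Z$ normalize $\h$. By (S1), $\r=\h$ and $Z\in\r$.

Thus $Z+u\in\g$ for some $u\in\un_Z$. Since $\ad Z$ is invertible on the nilpotent algebra $\un_Z$, this element is conjugate to $Z$ under $\exp\un_Z$. We may therefore assume that $Z\in\g$. Then $\g=\r\ltimes\n$ with $\n=\g\cap\un_Z$.

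\medskip
{\bf Step 2. The order.} Let $z(a)$ be the weight of $V_a$. Then $\n_\Co$ is a submodule of the sum of the spaces $V_a\wedge V_b$ with $z(a)+z(b)>0$. In this sum $b\ne a^*$, and $V_a\wedge V_b$ is irreducible for $b\neq a$. By (S1) and (S3), the sum is multiplicity-free. Hence $\n_\Co$ is the sum of its intersections with these spaces.

Write $a\to b$ if $\n_\Co$ meets $V_a\wedge V_{b^*}$ non-trivially. This relation implies $z(a)>z(b)$, and it is equivalent to $b^*\to a^*$ and to $\bar a\to\bar b$. Its transitive closure $\prec$ is therefore a partial order with the required symmetries. Put $C_a=\n_\Co\cap\Lambda^2V_a$.

Let $a\to b\to c$, and take elements $A\in V_a\wedge V_{b^*}$ and $B\in V_b\wedge V_{c^*}$ of $\n_\Co$. Suppose that $c\ne a^*$. Then $A$ annihilates $V_c$, so $[A,B]=AB$ on $V_c$. The spaces $BV_c$ span $V_b$ by irreducibility, and hence $a\to c$. If $c=a^*$, then $A$ and $B$ range over the whole spaces $V_a\wedge V_{b^*}$ and $V_b\wedge V_a$, and their commutators span $\Lambda^2V_a$.

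Now consider a shortest chain $a=a_0\to\dots\to a_j=c$. By the preceding paragraph, $a_{i+2}=a_i^*$ for all $i\le j-2$. If $j\geq3$, then $a_0^*\to a_1^*$, that is, $a_1\to a_0$, which is impossible. So $a\prec c$ implies $a\to c$ or $c=a^*$. It follows that $(\r,\prec,C)$ is admissible and that \eqref{ndef} holds. \qed

\section{Proof of Theorem \ref{Thol}}

The last assertion follows from 1), 2) and Theorem \ref{Talg}. In proving 1) we may take products of metrics, so we assume that $\g$ is weakly-irreducible. Steps 1 and 2 treat the case in which every isolated $a$ has $C_a=\Lambda^2V_a$. Step 3 treats the remaining non-exceptional algebras, and Step 4 proves 2).

\begin{lem}\label{Lgen}
Let $\h\subset\g$ be a subalgebra projecting onto $\r$. Suppose that for each irreducible summand $\m$ of $\n_\Co$ not contained in $[\n,\n]_\Co$, some element of $\h_\Co\cap\n_\Co$ has a non-zero $\m$-component. Then $\h=\g$.
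\end{lem}
\begin{proof}
The image of $\h_\Co\cap\n_\Co$ in $(\n/[\n,\n])_\Co$ is an $\r$-submodule. Since this quotient is multiplicity-free, the image is the whole quotient. As $\n$ is nilpotent, $\n\subset\h$.
\end{proof}

{\bf Step 1. A linear space of metrics with holonomy in $\g$.} Let $(M_0,g_0)$ be the symmetric space from (S2), with base point $o$ and connection $\nabla^0$. The $\r$-modules $V_a$, $\A$ and $\n$ define parallel bundles on $M_0$. Let $\OO_a$ be the set of germs at $o$ of complex-valued analytic functions with gradient in $V_a$. By the Frobenius theorem, applied on the complexification of $M_0$, these gradients span $V_a$.

Let $\Omega_a$ be the space of 1-forms $\sum f_i\,d\phi_i$ with $f_i,\phi_i\in\OO_a$. For $\alpha\in\Omega_a$, the tensor $\nabla^0\alpha$ is a section of $V_a\otimes V_a$, because $V_a$ is parallel and $d\alpha$ lies in $\Lambda^2V_a$.

Let $\HH$ be the complex span of the tensors
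\[h=\alpha\otimes\beta+\beta\otimes\alpha,\qquad\alpha\in\Omega_a,\quad\beta=d\psi,\quad\psi\in\OO_b,\]
such that $0\ne V_a\wedge V_b\subset\n_\Co$, the form $d\alpha$ takes values in $\n_\Co$, and $h$ vanishes at $o$ together with its first derivatives. The space $\HH$ is closed under conjugation. For $h\in\HH$ define $H$ and $T$ by
\[g_0(HX,Y)=h(X,Y),\qquad g_0(T_XY,U)=(\nabla^0_Yh)(X,U)-(\nabla^0_Uh)(X,Y).\]
For a generator of $\HH$ we have $H\in\A$ and, as a 2-form,
\begin{equation}\label{T}
T_X=(\nabla^0_{\cdot}\alpha)(X)\wedge\beta+(\nabla^0_\cdot\beta)(X)\wedge\alpha+\beta(X)\,d\alpha .
\end{equation}
Hence $H\in\A$ and $T_X\in\n_\Co$ for all $h\in\HH$.

Let $h\in\HH$ be real, and put $g=g_0+h$ on a small ball around $o$. The Koszul formula gives
\[\nabla_X=\nabla^0_X+\tfrac12(1+H)^{-1}(\nabla^0_XH+T_X).\]
The finite binomial series $u=(1+H)^{1/2}\in1+\A$ satisfies $g(X,Y)=g_0(uX,uY)$. Using $\nabla^0H=(\nabla^0u)u+u\nabla^0u$, we obtain $u\circ\nabla\circ u^{-1}=\nabla^0+A$, where
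\[A_X=\tfrac12u^{-1}T_Xu^{-1}+\tfrac12\big(u^{-1}\nabla^0_Xu-(\nabla^0_Xu)u^{-1}\big).\]
The operator $A_X$ is $g_0$-skew and is congruent to $\frac12T_X$ modulo $\A^2$. By \eqref{A2}, $A_X\in\n$. Therefore the holonomy algebra $\hol$ of $g$ at $o$ is contained in $\g$.

\medskip
{\bf Step 2. The curvature at $o$.} The form $A$ vanishes at $o$, and $A-\frac12T$ vanishes there to third order. So the curvature of $g$ at $o$ is
\[R=R^0+K_h,\qquad K_h=\tfrac12(d^{\nabla^0}T)_o .\]
The tensor $K_h$ takes values in $\n$ and depends linearly on $h$. Hence $\hol$ projects onto $\r$, and $\Ric(R)$ is non-degenerate by Lemma \ref{Lbar}.

Let $\m$ be an irreducible summand of $\n_\Co$. We claim that there are $h\in\HH$ and $X,Y\in\V$ such that $R^0(X,Y)=0$ and $K_h(X,Y)$ has a non-zero $\m$-component. All functions chosen below vanish at $o$.

\smallskip
\emph{Case 1: $\m\subset V_a\wedge V_b\subset\n_\Co$, possibly with $a=b$.} Choose $\phi\in\OO_a$ and $\psi\in\OO_b$ such that $\omega=(d\phi\wedge d\psi)_o$ has a non-zero $\m$-component. Put $\alpha=\phi\,d\phi$ and $\beta=\psi\,d\psi$. By \eqref{T}, $T=(\psi\,d\phi-\phi\,d\psi)\otimes\omega$ up to terms of second order. Thus $K_h=-\omega\otimes\omega$. Take $X\in V_{a^*}$ and $Y\in V_{b^*}$ with $\omega(X,Y)\ne0$. Since $b\neq a^*$, we have $R^0(X,Y)=0$.

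\smallskip
\emph{Case 2: $\m=C_a\ne\Lambda^2V_a$.} We may write $V_a=E\otimes F$ and $C_a=S^2E\otimes\Lambda^2F$. As $a$ is not isolated, some $c\ne a^*$ is comparable with $a$. If $c\prec a$, then $a\prec a^*\prec c^*$. In either case there is $b\ne a$ with $V_a\wedge V_b\subset\n_\Co$.

On the factor of the complexification of $M_0$ corresponding to $\s_a$, use the chart and the moving frame given by $\exp(x)\exp(y)$, where $x\in V_{a^*}$ and $y\in V_a$. The $V_{a^*}$-component of the Maurer--Cartan form is $dx$. Hence for $v\in V_a$ the function $\eta(v,x)$ belongs to $\OO_a$, and its gradient equals $v$ in this frame. Taking $v=e\otimes f_1$ and $v=e\otimes f_2$, we get $\phi_1,\phi_2\in\OO_a$ such that $d\phi_1\wedge d\phi_2$ is a nowhere zero section of $C_a$.

Put $\alpha=\phi_1^2\,d\phi_2$ and $\beta=d\psi$, where $\psi\in\OO_b$ and $d\psi_o\neq0$. By \eqref{T}, the $C_a$-component of $K_h$ is $(d\phi_1\wedge d\psi)\otimes(d\phi_1\wedge d\phi_2)$. Again we take $X\in V_{a^*}$ and $Y\in V_{b^*}$. The claim is proved.

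\smallskip
The claim gives finitely many non-zero linear functionals on $\HH$, one for each $\m$. Since $\HH$ is spanned by its real elements, there is a real $h$ on which none of them vanishes. For this $h$, Lemma \ref{Lgen} gives $\hol=\g$.

\medskip
{\bf Step 3. An isolated index with $\dim F=2$.} Now let $a$ be isolated, with $C_a=S^2E\otimes\Lambda^2F$, $\dim E\geq2$ and $\dim F=2$. Let $N$ and $C\subset\Lambda^2N$ be the real parts of $V_a+V_{\bar a}$ and $C_a+C_{\bar a}$. Then $V=N^*\oplus N$ and $\g=\r\ltimes C$, and the $\r$-module $C$ is irreducible. If $\bar a=a$, conjugation preserves $C_a$ and so does not exchange $E$ and $F$. Hence the graded algebra $N^*+\r+N$ is a special linear algebra over $\Real$, $\mathbb H$ or $\Co$.

Accordingly, a two-dimensional summand $E_0$ of $E$ gives a subalgebra $\kk\subset[\r,\r]$ that acts on a summand of $N^*$ as
\[\spl(2,\Real)\subset\so(2,2),\qquad\mathfrak{su}(2)\subset\so(4)\qquad\text{or}\qquad\spl(2,\Co)\subset\so(4,\Co),\]
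and trivially on a complement. There are non-flat analytic metrics with holonomy in $\kk$. Examples are $2dx^1dx^3+2dx^2dx^4+(x^4)^2(dx^3)^2$, the Eguchi--Hanson metric, and the holomorphic extension of the first one.

Multiplying by a flat space, we obtain on a ball $\Sigma$ an $N^*$-valued coframe $\vartheta$ and a torsion-free $\kk$-valued connection form $\omega$ with curvature $W\ne0$. The 2-form part of $W$ lies in $S^2E_0\otimes\Lambda^2F$, so $W\in C\otimes\kk$.

Following \cite{DM,CM}, consider on $\Sigma\times N$, with the coordinate $y\in N$, the form
\[\theta_-+\theta_0+\theta_+=e^{-\ad y}(\vartheta+\omega)+dy\]
with values in $N^*+\r+N$. Its curvature is $e^{-\ad y}W=W+[W,y]$. For the coframe $\theta=\theta_-+\theta_+$ this means that
\[d\theta+\theta_0\wedge\theta=[W,y],\qquad d\theta_0+\theta_0\wedge\theta_0=W+R^0 .\]
Put $g=\eta(\theta,\theta)$, and define $\kappa$ by
\[\eta(\kappa_XY,U)=\eta([W(Y,U),y],X).\]
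Then $\kappa_X\in C$. The Bianchi identity for $W$ gives $\kappa_XY-\kappa_YX=-[W(X,Y),y]$. So $\theta_0+\kappa$ is the Levi-Civita connection, and $\hol\subset\g$. The $\r$-component of its curvature $R$ is $R^0+W$. In particular, $\Ric(R)$ is non-degenerate by Lemma \ref{Lbar}.

Regard $R$ as a self-adjoint operator on $\Lambda^2V$. For $A\in\r$ we have $R(A)=R^0(A)+W_A$, where $W_A\in C$ is the contraction of the values of $W$ with $A$. Let $Z$ be equal to $1$ on $N$ and to $-1$ on $N^*$. Then $W_Z=0$, since $\kk$ is traceless on $N$. Also $R^0(Z)$ is a non-zero multiple of $Z$, since $\Ric(R^0)=\eta$. Hence $Z\in\hol$, and $\hol$ is graded by weights. So it contains $\r$ and all $W_A$, and therefore $\hol=\g$. Part 1) is proved.

\medskip
{\bf Step 4. The exceptional triples.} Let $a$ be as in the definition of an exceptional triple, so that $\s_a=\spl(E\oplus F^*)$. Let $\p$ be the differential of the complex of $\s_a$-valued forms on the abelian algebra $V_{a^*}$. For example, $\p k(X,Y)=[X,kY]-[Y,kX]$. Kostant's theorem \cite{Ko} gives the following facts, see \cite[Section 4.1.3]{CS}.
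\begin{itemize}
\item[(K1)] The map $\p$ is injective on $V_a$-valued 1-forms and on $V_a$-valued 2-forms.
\item[(K2)] The $\p$-closed $\r_a$-valued 2-forms make up a multiplicity-free module. It equals $\p(V_a\otimes V_a)$ if $\dim E\ge3$. If $\dim E=2$, there is one more irreducible summand, and it lies in $(\Lambda^2E\otimes S^2F)\otimes\r_a$.
\end{itemize}

\begin{lem}\label{Lc}
Every $\p$-closed element of $C_a\otimes\r_a$ belongs to $\p C_a$.
\end{lem}
\begin{proof}
These elements form a submodule. By (K2), it suffices to exclude the images of the three components of $V_a\otimes V_a$ different from $C_a$. Let $k=\lambda\otimes\mu$ with non-zero maps $\lambda:E^*\to E$ and $\mu:F^*\to F$. The 2-forms in $C_a$ vanish on all pairs $X=\epsilon\otimes\varphi$, $Y=\epsilon'\otimes\varphi$. On such a pair, the components of $\p k$ in $\gl(E)$ and $\gl(F^*)$ are
\[\varphi(\mu\varphi)\,(\lambda\epsilon\otimes\epsilon'-\lambda\epsilon'\otimes\epsilon)\qquad\text{and}\qquad
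\big(\epsilon(\lambda\epsilon')-\epsilon'(\lambda\epsilon)\big)\,\varphi\otimes\mu\varphi .\]
They vanish identically only if $\mu$ is skew and $\lambda$ is symmetric.
\end{proof}

Suppose that $\g$ is the holonomy algebra of a manifold. Since $a$ is isolated, there is an invariant orthogonal decomposition $\V=(V_a+V_{a^*})\oplus\V'$, and $V_a$ is invariant. Let $\pr$ be the projection onto $V_a$, and let $X^-$ be the class of $X$ in $\V/V_a^\perp\cong V_{a^*}$. Let $\Omega$ be the curvature of the bundle $V_a$.

By \eqref{split}, only a tensor in $\R(\r_a\ltimes C_a)$ contributes to $\Omega$. Its component in $S^2\r_a$ is a multiple of $R^0$ by (S4). Its component in $C_a\otimes\r_a$ is $\p$-closed by the Bianchi identity, so Lemma \ref{Lc} applies to it. Hence at every point
\begin{equation}\label{Om}
\Omega(X,Y)=[X^-,kY]-[Y^-,kX],\qquad k\in\Co\pr+\,C_a .
\end{equation}
The space $\Co\pr+\,C_a$ is $\g$-invariant, and $k$ is unique by (K1). So $k$ is a smooth section of a parallel bundle.

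Put $\tau(X,Y)=(\nabla_Xk)Y-(\nabla_Yk)X$. The second Bianchi identity says that the cyclic sum of $[U^-,\tau(X,Y)]$ vanishes. Taking $X,Y\in V_a^\perp$, we get $\tau(X,Y)=0$ for such vectors. Taking only $X\in V_a^\perp$ and using (K1), we get $\tau(X,\cdot\,)=0$. A second application of (K1) gives $\tau=0$.

At a point, write $\nabla_Xk=\sigma(X)\pr+\,c_X$ with $c_X\in C_a$. The equation $\tau=0$ has the following consequences.
\begin{itemize}
\item For $X\in\V'$ it gives $\nabla_Xk=0$.
\item For $X,Y\in V_a$ it gives $\sigma(X)Y=\sigma(Y)X$, so $\sigma=0$ on $V_a$.
\item For $X\in V_a$ and $Y\in V_{a^*}$ it gives $c_XY=\sigma(Y)X$. A skew operator of rank at most one is zero, so $c_X=0$ and $\sigma=0$ on $V_{a^*}$.
\item For $X,Y\in V_{a^*}$ it gives $c_XY=c_YX$. As $c_X$ is skew, $c_X=0$.
\end{itemize}
Thus $k$ is parallel and commutes with $\g$. Commuting with the centre of $\r_a$, it is a multiple of $\pr$. Commuting with $C_a$, it is zero. By \eqref{Om}, the bundle $V_a$ is flat. This is a contradiction, since $\g$ acts non-trivially on $V_a$. \qed

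\section{Proof of Theorem \ref{TKE}}

By Theorem \ref{Talg}, we need only consider the algebras \eqref{gplus}. In this section all indices belong to $I^+$. We identify $T^{1,0}$ with $\V^+$ and $T^{0,1}$ with its dual. For $x\in V_a$ and $\xi\in V_{a^*}$, let $D(x,\xi)\in\r_a$ be the multiple of $[x,\xi]$ normalized by $\tr_{V_a}D(x,\xi)=\eta(x,\xi)$.

\medskip
{\bf Step 1. Necessity.} Suppose that $\g$ is the holonomy algebra of an Einstein metric with non-zero scalar curvature. Suppose also that $a\lessdot c$, where $a$ is minimal, $c$ is maximal and both are rigid.

For $X,Y\in T^{1,0}$ and $\xi,\zeta\in T^{0,1}$, the expression $\eta(R(X,\xi)Y,\zeta)$ is symmetric in $X,Y$ and in $\xi,\zeta$. Define endomorphisms $\rho_m$ of $T^{1,0}$ by letting $\eta(\rho_mX,\xi)$ be the trace of $R(X,\xi)$ on the parallel subquotient corresponding to $V_m$. By the two symmetries, $\rho_m$ has a non-zero block $V_l\to V_k$ only if $k\preceq m\preceq l$. The Einstein condition says that $\sum_m\rho_m=\lambda$ is a non-zero constant.

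Consider the parallel subquotient
\[Q=\bigoplus_{k\preceq c}V_k\ \Big/\bigoplus_{k\prec c,\ k\ne a}V_k ,\]
which is an extension of $V_c$ by $V_a$. Since $a\lessdot c$, only $\rho_a$ and $\rho_c$ induce non-zero operators on $Q$. So $\rho_a+\rho_c=\lambda$ on $Q$. The operator $\rho_a$ takes values in $V_a$, and $\rho_c$ annihilates $V_a$. Hence $\rho_a/\lambda$ is a projection of $Q$ onto $V_a$.

As $a$ is minimal, $V_a$ is a parallel subbundle. By the symmetry in $\xi,\zeta$, the operator $R(X,\xi)|_{V_a}$ depends only on the restriction of $\xi$ to $V_a$. For fixed $X$ it defines an element of the first prolongation of $\r_a\subset\gl(V_{a^*})$. Using (S4) and taking traces, we get
\[R(X,\xi)|_{V_a}=D(\rho_aX,\xi).\]
By the second Bianchi identity, $D((\nabla_\zeta\rho_a)X,\xi)$ is symmetric in $\xi,\zeta\in T^{0,1}$. It therefore defines an element of the second prolongation, which is zero. Thus $\rho_a$ is parallel along $T^{0,1}$.

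Exchanging $T^{1,0}$ and $T^{0,1}$, we see in the same way that $\rho_c$ is parallel along $T^{1,0}$. So $\rho_a=\lambda-\rho_c$ is parallel on $Q$ in all directions, and $V_a$ has an invariant complement in $Q$. This contradicts the inclusion $\Hom(V_c,V_a)\subset\g^+$.

\medskip
{\bf Step 2. Einstein potentials.} Let $z=(z_a)$ be the position vector in $\V^+$, and put $w_a=\overline{z_{a'}}\in V_{a^*}$. Let $G_a$ be the connected group with Lie algebra $\r_a$.

We recall the standard potential of a Hermitian symmetric space \cite{Lo}. The Bergman operator $B_a(x,\xi)=1-D(x,\xi)+\cdots$ of the Jordan pair $(V_a,V_{a^*})$ lies in $G_a$ for small $x,\xi$. The holomorphic function $\Phi_a=-\log\det B_a$ contains only terms of bidegree $(j,j)$, and its mixed Hessian is $B_a^{-1}$. Thus
\begin{equation}\label{MA}
\p_x\p_\xi\Phi_a\in G_a,\qquad\det\p_x\p_\xi\Phi_a=e^{\Phi_a}.
\end{equation}
Since $D$ is canonical, we also have $\overline{\Phi_a(x,\xi)}=\Phi_{a'}(\bar\xi,\bar x)$.

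For each $a$ define a $V_a$-valued function $\gamma_a$ as follows.
\begin{itemize}
\item If $a$ is rigid, put $\gamma_a=\exp(\tau_a)z_a$. Here $\tau_a$ is a $[\r_a,\r_a]$-valued bilinear function of $(z_l)_{l\succ a}$ and $(w_k)_{k\prec a}$.
\item If $a$ is flexible, put $\gamma_a=(1+\sigma_a)z_a$. Here $\sigma_a$ is a polynomial of degree 2 in $z_a$ and of degree 2 in $(w_k)_{k\prec a}$, homogeneous in each group of variables.
\end{itemize}
In both cases $\p\gamma_a/\p z_a\in G_a$ near the origin. Put $\delta_a=\overline{\gamma_{a'}}$ and
\[\Psi_a=\Phi_a(\gamma_a,\delta_a)+\log\det\frac{\p\gamma_a}{\p z_a}+\log\det\frac{\p\delta_a}{\p w_a},\qquad\Psi=\sum_a\Psi_a .\]
Then $\overline{\Psi_a}=\Psi_{a'}$, so $\Psi$ is real.

The function $\Psi_a$ depends only on the $z_l$ with $l\succeq a$ and the $w_k$ with $k\preceq a$. Hence the mixed Hessian $G=\p_z\p_w\Psi$ has a block $V_l\to V_k$ only if $k\preceq l$, and its diagonal blocks are $\p_{z_a}\p_{w_a}\Psi_a$. Moreover, $\gamma_a$ does not depend on $w_a$, and $\delta_a$ does not depend on $z_a$. By the chain rule and \eqref{MA}, the diagonal block with index $a$ lies in $G_a$ and has determinant $e^{\Psi_a}$. Therefore
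\[\det G=e^{\Psi},\]
and $\Psi$ is the potential of an Einstein metric with non-zero scalar curvature. Its connection form $G^{-1}\p G$ takes values in $\g^+$, and $G(0)=1$. So its holonomy algebra $\hol$ at the origin is contained in $\g$.

\medskip
{\bf Step 3. The holonomy algebra.} Up to terms of order six, $\Psi$ equals $\sum_a\Phi_a(z_a,w_a)+\Theta+\bar\Theta$, where
\[\Theta=\sum_{a\text{ rigid}}\eta(\tau_az_a,w_a)+\sum_{a\text{ flexible}}(\dim V_a+2)\,\sigma_a .\]
The monomials of $\Theta+\bar\Theta$ are of the types
\[z_mz_lw_mw_k\ \ (k\prec m\prec l),\qquad z_mz_mw_kw_j\ \ (k,j\prec m),\qquad w_mw_mz_lz_j\ \ (m\prec l,j).\]
At the origin, $R(X,\xi)=-\p_X\p_\xi G$. For $X\in V_l$ and $\xi\in V_{k^*}$, the block $V_c\to V_a$ of this operator is given by the monomials of type $z_lz_cw_kw_a$.

If $k=l$, the diagonal part of $R(X,\xi)$ is $-D(X,\xi)$. Hence $\hol$ projects onto $\r$. If $k\lessdot l$, the diagonal part is zero, so $R(X,\xi)\in\hol_\Co\cap\n_\Co$.

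The summands of $\n_\Co$ outside $[\n,\n]_\Co$ are the spaces $\Hom(V_c,V_a)$ with $a\lessdot c$. By Lemma \ref{Lgen}, it suffices to arrange that for each such pair, $\Theta+\bar\Theta$ contains a monomial of type $z_lz_cw_kw_a$ with $k\lessdot l$. There are three cases.
\begin{itemize}
\item If $c$ is flexible, then $\sigma_c$ can contain a monomial of type $z_cz_cw_aw_a$.
\item If $c$ is rigid and not maximal, choose $l$ with $c\lessdot l$. Since $[\r_c,\r_c]\ne0$, the term $\eta(\tau_cz_c,w_c)$ can contain a monomial of type $z_lz_cw_cw_a$.
\item Otherwise $a$ is flexible or not minimal, by the hypothesis of the theorem. One of the first two cases then applies to $c'\lessdot a'$, and the required monomial can occur in $\bar\Theta$.
\end{itemize}
In each case the relevant coefficient of $\Theta+\bar\Theta$ is the sum of a linear and an antilinear function of the $\tau_m$ and $\sigma_m$, at least one of which is non-zero. For a generic choice of $\tau_m$ and $\sigma_m$ none of these coefficients vanishes, and $\hol=\g$. \qed

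\section{Proof of Theorem \ref{Tred}}

For $\f\subset\gl(Q)$, let $\K(\f)$ be the space of $\f$-valued 2-forms on $Q$ satisfying the first Bianchi identity. Let $\K^1(\f)\subset Q^*\otimes\K(\f)$ be the subspace defined by the second Bianchi identity. We use the following result \cite{MS,Br}: \emph{if $\f$ is irreducible, is spanned by the values of $\K(\f)$ and has $\K^1(\f)\ne0$, then it is the holonomy algebra of an analytic torsion-free connection.}

\medskip
{\bf Step 1. Necessity.} Let $\r\subset\lev_Z$ be a reductive part of a holonomy algebra $\g$. Let $N$ be the part of $V$ of positive weight. If $N=0$, then (a) holds.

Suppose that $N=L$ is a line. Let $S$ be the kernel of $Z$, and let $\h\subset\so(S)$ be the induced algebra. Take $R\in\R(\g)$ and $Y\in V$. The map sending $X\in S$ to the $\so(S)$-component of $R(X,Y)$ belongs to $\PP(\h)$, by the pair symmetry and the Bianchi identity. We have $R(L,S)=0$, because $L\wedge S$ is orthogonal to $\g$. The same two identities then show that $R(L,Y)$ has zero $\so(S)$-component. So $\h$ is spanned by the values of $\PP(\h)$, and Lemma \ref{Lcr} gives (b).

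Suppose that $\dim N\ge2$. Choose an irreducible $\r$-submodule $N_1$ of the highest weight space. It is $\g$-invariant. If $N_1$ is a line, then (c) holds. Otherwise let $\f$ be the irreducible algebra induced on $Q=V/N_1^\perp=N_1^*$, and let $\Omega$ be the curvature of the bundle $Q$. For every linear section $j:Q\to V$, the Bianchi identities give
\[j^*\Omega\in\K(\f),\qquad j^*\nabla\Omega\in\K^1(\f).\]
Since $\dim Q\ge2$, a generic pair of vectors lies in the image of a section. Hence $\f$ is spanned by the values of $\K(\f)$. If $\K^1(\f)\ne0$, then (d) holds.

Let $\K^1(\f)=0$. Then $\dim Q\geq3$, since in dimension two $\K^1(\f)=Q^*\otimes\K(\f)$. A generic triple of vectors now lies in the image of a section, so $\nabla\Omega=0$. The first prolongation of $\f$ is zero, because an element $t$ of it gives $\mu\otimes(\mu\wedge t)\in\K^1(\f)$ for all $\mu\in Q^*$. For $X\in N_1^\perp$, the map $\Omega(X,\cdot\,)$ lies in this prolongation by the Bianchi identity, so it vanishes. Thus $\Omega$ is an invariant element of $\K(\f)$ whose values span $\f$. So $\f$ is the holonomy algebra of an affine symmetric space, and (d) holds again.

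\medskip
{\bf Step 2. Sufficiency of (b).} Condition (a) is trivially sufficient, so assume (b). Write $V=L\oplus S\oplus L^*$ invariantly, and let $\h$ be the algebra induced on $S$. Either $\r=\Real\oplus\h$, or $\r$ is the graph of a linear map $\varphi:\h\to\Real$.

Since $R(\,\cdot\,,Y)\in\PP(\h)$ for $R\in\R(\h)$, the values of $\PP(\h)$ span $\h$. Choose a polynomial curve $P_u$ that spans $\PP(\h)$. The 2-form $x\mapsto P_u(x)$ on $S$ is closed, so it equals $\frac12d_x\alpha_u$ for a polynomial family of 1-forms $\alpha_u$. As in \cite{Gmet}, put
\[g=2\,du\,dv+\eta(dx,dx)+2\alpha_u\,du+f\,du^2,\]
where $f=v^2$ in the first case and $f=2v\,\varphi(P_u(x))$ in the second.

The line $L=\Real\p_v$ is parallel. The connection induced on $L\oplus L^\perp/L$ has the $\r$-valued form $(\frac12\p_vf,\,P_u(x))\,du$. This form vanishes on the $u$-axis, and its curvature along the axis spans $\r$. So $\r$ is a reductive part of the holonomy algebra of $g$.

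\medskip
{\bf Step 3. Sufficiency of (c) and (d).} Write $V=N\oplus S\oplus N^*$ invariantly. Let $\un$ be the nilradical of the stabilizer of $N$ in case (d), and of the flag $L\subset N$ in case (c), where $L$ is the invariant line. We first construct, on a ball $\Sigma$, an $N^*$-valued coframe $\vartheta$, an $\r$-valued connection form $\omega$ with holonomy algebra $\r$, and a 1-form $\beta$ with values in $\un\cap\gl(N^*)$, such that
\begin{equation}\label{tf}
d\vartheta+(\omega+\beta)\wedge\vartheta=0 .
\end{equation}

In case (c), choose an invariant decomposition $N^*=L^*\oplus N'$, with coordinates $u$ and $x=(x^1,\dots)$. Let $A(u)$ be a curve that spans $\r$, and put
\[\vartheta=(du,dx),\qquad\omega=x^1A(u)\,du .\]
Let $\beta$ be the form $x^1A(u)\,dx$, regarded as a form with values in $\Hom(L^*,N')$. Then \eqref{tf} holds. The form $\omega$ vanishes on the $u$-axis, and its curvature there spans $\r$.

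In case (d), write $\r=\f\oplus\kk$, where $\kk$ is the ideal acting trivially on $N$. Let $(\vartheta,\omega_\f)$ be an analytic torsion-free connection with holonomy algebra $\f$. Put $\beta=0$ and
\[\omega=\omega_\f+x^1A(x^2)\,dx^2,\]
where $A$ is a smooth curve that spans $\kk$ and vanishes near $0$. The holonomy algebra of $\omega$ contains $\f$ by analyticity, and it projects onto $\kk$. So it equals $\r$.

In both cases put $\hat\omega=\omega+\beta$. On $\Sigma\times N^\perp$, with the coordinate $v\in N^\perp$, take the $V$-valued coframe $\theta=\vartheta+dv+\hat\omega v$ and the metric $g=\eta(\theta,\theta)$. By \eqref{tf}, the metric connection $\hat\omega$ has torsion $(d\hat\omega+\hat\omega\wedge\hat\omega)v$. This tensor lies in $\Lambda^2N\otimes N^\perp$.

The difference between $\hat\omega$ and the Levi-Civita connection is a linear combination of permutations of the torsion. It therefore takes values in $N\wedge N^\perp\subset\un$. So the Levi-Civita connection form is congruent to $\omega$ modulo $\un$, and $\r$ is a reductive part of its holonomy algebra. \qed

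\section{Examples}

{\bf Small index.} In Lorentzian signature, the weakly-irreducible, not irreducible algebras of Theorem \ref{Thol} are $(\Real\oplus\h)\ltimes\Real^n$, where $\h\subset\so(n)$ is an s-algebra. In $\un(1,n+1)$ with $n\geq1$ they are $(\Co\oplus\kk)\ltimes(\Co^n\ltimes\Real)$, where $\kk\subset\un(n)$ is an s-algebra. These algebras appear in \cite{Gth}. The minimal and the maximal index of $I^+$ correspond to one-dimensional modules and are flexible. So all these subalgebras of $\un(1,n+1)$ are holonomy algebras of Einstein metrics.

\medskip
{\bf Subalgebras of maximal rank.} Let $p+q$ be even. A Cartan subalgebra of $\so(p,q)$ is an s-algebra, since its complexification comes from a product of 2-spheres. An exceptional algebra does not have maximal rank, because $\dim E+\dim F-1<\dim E\cdot\dim F$. Hence \emph{every subalgebra of $\so(p,q)$ containing a Cartan subalgebra is a holonomy algebra.}

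\medskip
{\bf A holonomy algebra without Einstein metrics.} Let $I^+=\{a\prec a'\}$, $V_a=\Co^3$ and $\r_a=\Co\oplus\so(3,\Co)$. Then
\[\g=\left\{\begin{pmatrix}A&B\\0&-\bar A^t\end{pmatrix}\ \middle|\ A\in\Co\oplus\so(3,\Co),\ \bar B^t=-B\right\}\subset\un(3,3).\]
This algebra has a curvature tensor of Einstein type, and it is a holonomy algebra by Theorem \ref{Thol}. By Theorem \ref{TKE}, and since $\g\not\subset\mathfrak{su}(3,3)$, it is not the holonomy algebra of any Einstein metric.

\end{document}
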